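\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{remark}{Remark}
\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tdeg}{\deg_{\pm}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\AI}{AI}
\DeclareMathOperator{\rdeg}{rdeg}

\title{Tight Degree Bounds for Almost All Boolean Functions:\\
Threshold Degree, Algebraic Immunity \& Rational Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

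\begin{document}
\maketitle
\thispagestyle{empty}

\begin{abstract}
A real polynomial that reproduces the values of a typical Boolean function on $n$ bits has degree $n$. How far can the degree drop if the polynomial only has to have the correct \textit{sign} on every input? Counting sign patterns shows that it cannot drop below $\lfloor n/2\rfloor$. In the early 1990s, Wang and Williams, and independently Aspnes, Beigel, Furst and Rudich, conjectured that degree $\lceil n/2\rceil$ is enough for almost all functions. O'Donnell and Servedio proved that $n/2+O(\sqrt{n\log n})$ is enough.

We prove the following:
\begin{itemize}
\item \textbf{The Conjectured Bound on Threshold Degree:} Almost every Boolean function has threshold degree $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$. For even $n$, it is exactly $n/2$.
\item \textbf{Tight Bounds on the Exceptions:} For every $n/2\le d<n$, the fraction of functions with threshold degree above $d$ is $2^{-(1+o(1))2^{d+1}}$.
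\item \textbf{Algebraic Immunity and Rational Degree:} For almost every function, these two measures also equal $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$. In particular, almost every function of an even number of variables has optimal algebraic immunity.
\end{itemize}
The proof compares the number of functions with the number of sign patterns and shows that the two are nearly equal. The main step is that Reed--Muller codes of rate $\frac12-\Theta(1/\sqrt n)$ can be decoded after a random half of the coordinates is erased.
\end{abstract}

\newpage
\tableofcontents
\thispagestyle{empty}
\newpage
\setcounter{page}{1}

\section{Introduction}\label{sec:intro}

Given a Boolean function $f:\{0,1\}^n\to\{0,1\}$, it is often useful to write it as the sign of a real polynomial of low degree. Geometrically, we embed the cube by listing all monomials of degree at most $d$, and we ask for a hyperplane that separates the zeros of $f$ from its ones. Such representations have been studied since the work of \citet{MP69} on perceptrons. We start from two observations:
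\begin{itemize}
\item First, \textit{counting tells us when representations cannot exist}. Few real parameters produce few sign patterns. If there are far fewer patterns than functions, then most functions have no representation. For polynomials on the cube, this happens for every $d<\lfloor n/2\rfloor$.
\item Second, \textit{the usual count says nothing once $d$ reaches $n/2$}. It is only an upper bound, attained by points in general position. The embedded cube is far from general position: for $d=n/2$ it spans more than $2^{n-1}$ dimensions, yet it has linearly dependent subsets of only $2^{n/2+1}$ points.
\end{itemize}

\paragraph{Representation Task.} We want to know whether these dependencies matter for a typical function:
\begin{center}
\textit{As soon as the count of sign patterns allows it, is almost every\\ Boolean function the sign of a polynomial of degree at most $d$?}
\end{center}

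\paragraph{Our Contribution.} We show that the answer is yes, and we determine how rare the exceptions are (Sec.~\ref{sec:threshold}). The proof rests on a theorem about polynomials over $\F_2$ that vanish on a random half of the cube (Sec.~\ref{sec:vanish}). The same theorem gives the typical algebraic immunity and rational degree (Sec.~\ref{sec:other}).

\subsection{Related Work}

Throughout, ``almost all'' refers to a fraction of the $2^{2^n}$ functions that tends to $1$ as $n\to\infty$.

\begin{definition}[Threshold Degree]
The \emph{threshold degree} $\tdeg(f)$ of $f:\{0,1\}^n\to\{0,1\}$ is the least degree of a real polynomial $P$ such that $(-1)^{f(x)}P(x)>0$ for all $x\in\{0,1\}^n$.
\end{definition}

Every function has threshold degree at most $n$, and parity needs $n$ \citep{MP69}. \citet{WW91} and \citet{ABFR94} independently conjectured that almost all functions have threshold degree $\lfloor n/2\rfloor$ or $\lceil n/2\rceil$. The lower bound was proved by \citet{Ant95} and by Alon (see \citealp{Saks93}). The best upper bound we know of is $n/2+O(\sqrt{n\log n})$, due to \citet{OS08}.

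Our starting point is the method by which \citet{CI23} bound the dimension of ordinal embeddings, following \citet{AFR85} and \citet{BL05}. They express each constraint as the sign of a polynomial in the unknown coordinates, and then compare the number of sign patterns with the number of instances. We make the same comparison, but we need to bound the number of patterns from below. Lower bounds of this kind have been derived from the linear independence of random points of the cube by \citet{Zuev89} for $d=1$, and by \citet{BV19} for $d\le n^{0.9}$. These works estimate the logarithm of the number of patterns. Here $d$ is about $n/2$, and we need the number itself up to a factor $1+o(1)$.

\subsection{Motivating Questions}

\begin{itemize}
\item \textbf{Q1} (Typical Degree): Can the term $O(\sqrt{n\log n})$ be removed entirely?
\item \textbf{Q2} (Exceptions): A function that equals parity on a subcube of dimension $d+1$ has threshold degree above $d$. For $d\ge n/2$, is there a much more likely obstruction?
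\item \textbf{Q3} (Zeros Instead of Signs): Is the typical degree still $n/2$ if we prescribe where the polynomial vanishes, either over $\F_2$ or over $\R$?
\end{itemize}

\subsection{Our Results}

\begin{itemize}
\item (R1) Almost every $f$ satisfies $\lfloor n/2\rfloor\le\tdeg(f)\le\lceil n/2\rceil$ (Theorem~\ref{th:main}). This proves the conjecture stated above.
\item (R2) For all $n/2\le d<n$, a uniformly random $f$ has $\tdeg(f)>d$ with probability $2^{-(1+o(1))2^{d+1}}$ (Theorem~\ref{th:tail}). A single parity subcube therefore accounts for the leading term in the exponent.
\item (R3) The algebraic immunity and the rational degree of almost every $f$ lie between $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ (Theorems~\ref{th:ai} and~\ref{th:rdeg}).
\end{itemize}
For odd $n$, Wang and Williams further predicted that the two values in (R1) are asymptotically equally likely. We do not prove this refinement; see Remark~\ref{rem:odd}.

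\subsection{Our Techniques}

We never construct a polynomial for a given $f$. The number of sign patterns of a family of linear forms is given exactly by a classical alternating sum over subfamilies. We read that sum as an expectation over a uniformly random subset $S$ of the cube. It then says that almost all patterns occur if the embedded points of $S$ are linearly independent with high probability. A dependency, reduced modulo $2$, is a nonzero polynomial over $\F_2$ of degree at most $n-d-1$ that vanishes outside $S$.

This is a question about decoding Reed--Muller codes from random erasures. \citet{KKMPSU17} proved that these codes achieve capacity, which handles any fixed gap between the rate and the fraction of surviving coordinates. Through our reduction, their theorem gives threshold degree $n/2+o(\sqrt n)$. The conjecture requires a gap of only $\Theta(1/\sqrt n)$, the contribution of a single layer of monomials.

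We treat polynomials of large and of small support separately. Those of relative support below $2^{-C\sqrt{n\log n}}$ are few enough for a union bound. This follows from the derivative method of \citet{KLP12}, as refined by \citet{ASW15} and \citet{SS20}. For the others, we follow \citet{KKMPSU17} and study the probability that one coordinate cannot be recovered. Across a gap of order $1/\sqrt n$, the sharp threshold theorem of \citet{FK96} lowers this probability to $2^{-c\sqrt n}$, which is not enough. The theorem of \citet{BK97} for $\GL(n,\F_2)$ lowers it to $2^{-c\sqrt n\log n}$, and then the two ranges overlap.

The tools in this plan are known. The Bourgain--Kalai theorem was applied to Reed--Muller codes by \citet{KKMPSU17}. Weight bounds were used to pass from one coordinate to the whole codeword by \citet{KKMPU16} and \citet{AS23}, and supports of subcodes were used for that purpose by \citet{PSZ25}. What we add is a combination that works within one layer of capacity and has the optimal error exponent, together with its use for counting sign patterns. Appendix~\ref{app:proofs} gives short proofs of the two known estimates in the forms we need.

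\subsection{Further Motivation and Related Work}

Regarding threshold degree (Q1, Q2), upper bounds lead to learning algorithms through linear programming \citep{KS04}. The measure also determines classical and quantum query complexity with unbounded error \citep{MNR11}. The survey of \citet{Saks93} describes its role in circuit complexity.

Regarding prescribed zeros (Q3), algebraic immunity measures the resistance of a Boolean function to algebraic attacks on stream ciphers \citep{CM03,MPC04}. It never exceeds $\lceil n/2\rceil$. \citet{Did06} used the connection with erasure decoding to show that it is at least $n/2-O(\sqrt{n\log n})$ for almost all balanced functions. For rational degree, \citet{Iyer23} proved a lower bound of $n/2-O(\sqrt n)$ for almost all functions.

\section{Preliminaries}\label{sec:prelim}

We write $N=2^n$ and $\binom{n}{\le d}=\sum_{i\le d}\binom ni$, and we identify $\{0,1\}^n$ with $\F_2^n$. Polynomials on the cube are multilinear. We always assume that $n$ exceeds a large absolute constant, which we do not optimize. A \emph{$p$-random} subset contains each element independently with probability $p$.

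Let $r_0=\lfloor n/2\rfloor-1$. Since $2\binom{n}{\le r_0}+\binom{n}{\lfloor n/2\rfloor}\le N$ and $\binom{n}{\lfloor n/2\rfloor}\ge N/(2\sqrt n)$, we have
\begin{equation}\label{eq:rate}
\binom{n}{\le r_0}\le\Big(\frac12-\frac1{4\sqrt n}\Big)N.
\end{equation}

\begin{definition}[Reed--Muller Code, Weight]
The space $\RM(r)$ consists of the functions $g:\F_2^n\to\F_2$ given by polynomials of degree at most $r$. The \emph{weight} $|g|$ is the number of $x$ with $g(x)=1$.
\end{definition}

\begin{fact}[{\citealp[Ch.~13]{MS77}}]\label{fact:rm}
Let $0\le r<n$. The space $\RM(r)$ has dimension $\binom n{\le r}$ and is invariant under invertible affine maps of $\F_2^n$. Its nonzero elements have weight at least $2^{n-r}$. Its orthogonal complement under the form $\sum_xg(x)g'(x)$ is $\RM(n-r-1)$.
\end{fact}

\begin{definition}[Influence]
Let $\phi$ be a $\{0,1\}$-valued function on the subsets of a finite set, and let $S$ be $p$-random. The \emph{influence} of $y$ is $\Inf_y(\phi)=\Pr[\phi(S\cup\{y\})\ne\phi(S\setminus\{y\})]$. The \emph{total influence} is $\Inf(\phi)=\sum_y\Inf_y(\phi)$.
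\end{definition}

We use the Margulis--Russo formula: for any real function $\Phi$ of a $p$-random set $S$,
\begin{equation}\label{eq:russo}
\frac{d}{dp}\E\,\Phi(S)=\sum_y\E\big[\Phi(S\cup\{y\})-\Phi(S\setminus\{y\})\big].
\end{equation}
We also use two standard tail bounds. If a function of $m$ independent bits changes by at most $1$ when one bit changes, then it deviates from its mean by at least $a$ in a given direction with probability at most $e^{-2a^2/m}$ (Hoeffding, McDiarmid). A Poisson variable of mean $\lambda$ is at most $\lambda/2$ with probability at most $e^{-\lambda/8}$.

\section{Sign Patterns and the Threshold Degree}\label{sec:threshold}

This section derives our two results on threshold degree from Theorem~\ref{th:vanish}, which is proved independently in Sec.~\ref{sec:vanish}.

\subsection{Tight Bounds for Degree $d\ge n/2$}

\begin{theorem}\label{th:tail}
Let $n$ be large enough and let $f:\{0,1\}^n\to\{0,1\}$ be uniformly random. For every integer $d$ with $n/2\le d<n$,
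\[
2\cdot2^{-2^{d+1}}\ \le\ \Pr[\tdeg(f)>d]\ \le\ 2\cdot2^{-(1-n^{-2})2^{d+1}}.
\]
\end{theorem}

\begin{proof}
For the lower bound, fix a subcube of dimension $d+1$. With probability $2\cdot2^{-2^{d+1}}$, the restriction of $f$ to it is parity or its negation. In that case $(-1)^{f(x)}P(x)$ sums to zero over the subcube for every $P$ of degree at most $d$, so $\tdeg(f)>d$. We turn to the upper bound.

\medskip
\noindent\textbf{Boolean Functions as Sign Patterns.} Let $D=\binom n{\le d}$, and map each $x\in\{0,1\}^n$ to the nonzero vector
\[
v(x)=\Big(\prod_{i\in I}x_i\Big)_{|I|\le d}\in\R^D.
\]
A polynomial with coefficient vector $c\in\R^D$ takes the value $\langle c,v(x)\rangle$ at $x$.

\begin{definition}[Sign Patterns]
A \emph{sign pattern} of nonzero vectors $v_1,\dots,v_N\in\R^D$ is a vector $\sigma\in\{-1,+1\}^N$ for which some $c\in\R^D$ satisfies $\sigma_i\langle c,v_i\rangle>0$ for all $i$.
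\end{definition}

The functions with $\tdeg(f)\le d$ correspond bijectively to the sign patterns of the vectors $v(x)$. Sign patterns are the regions of a hyperplane arrangement, so they can be counted exactly.

\begin{fact}[\citealp{Cov65,Win66,Zas75}]\label{fact:signs}
The number of sign patterns of nonzero vectors $v_1,\dots,v_N\in\R^D$ equals
\begin{equation}\label{eq:signs}
\sum_{S\subseteq\{1,\dots,N\}}(-1)^{|S|-\rank(S)},
\end{equation}
where $\rank(S)$ is the dimension of the span of $\{v_i:i\in S\}$. It is at most $2\binom{N-1}{\le D-1}$, with equality if $\rank(S)=\min(|S|,D)$ for all $S$.
\end{fact}

Let $S$ be a uniformly random subset of the cube, and call $S$ \emph{dependent} if the vectors $v(x)$, $x\in S$, are linearly dependent. Dividing \eqref{eq:signs} by the number $2^N$ of Boolean functions gives
\begin{equation}\label{eq:expect}
\Pr[\tdeg(f)\le d]=\E\,(-1)^{|S|-\rank(S)}\ge1-2\Pr[S\text{ is dependent}].
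\end{equation}

\medskip
\noindent\textbf{Dependencies as Polynomials over $\F_2$.} Suppose that $S$ is dependent. The vectors $v(x)$ are integral, so $\sum_{x\in S}a_xv(x)=0$ for some integers $a_x$ with greatest common divisor $1$. Put $g(x)=a_x\bmod2$ on $S$, and $g(x)=0$ elsewhere. Then $g$ is nonzero and is orthogonal over $\F_2$ to every monomial of degree at most $d$. By Fact~\ref{fact:rm}, $g\in\RM(r)$ for $r=n-d-1$. Note that $0\le r\le r_0$.

\medskip
\noindent\textbf{Final Comparison: Functions vs Signs.} The polynomial $g$ vanishes on the complement of $S$, which is also uniformly random. Theorem~\ref{th:vanish} therefore gives
\begin{equation}\label{eq:dependent}
\Pr[S\text{ is dependent}]\le2^{-(1-n^{-2})2^{d+1}}.
\end{equation}
Substituting this into \eqref{eq:expect} proves the upper bound.
\end{proof}

\subsection{The Threshold Degree of Almost All Functions}

\begin{theorem}\label{th:main}
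Almost every Boolean function $f$ on $n$ bits satisfies
\[
\lfloor n/2\rfloor\le\tdeg(f)\le\lceil n/2\rceil.
\]
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{th:tail} with $d=\lceil n/2\rceil$. For the lower bound we repeat the count of Anthony and Alon. Let $D=\binom n{\le r_0}$. By Fact~\ref{fact:signs}, at most $2\binom{N-1}{\le D-1}\le\binom N{\le D}$ functions have threshold degree at most $r_0$. By \eqref{eq:rate} and Hoeffding's inequality, this number is at most $2^Ne^{-N/(8n)}$.
\end{proof}

\begin{remark}\label{rem:odd}
For odd $n$ and $d=(n-1)/2$ we have $D=N/2$, so the upper bound in Fact~\ref{fact:signs} is $2^{N-1}$. Comparing \eqref{eq:signs} with its value in general position gives
\[
0\le\tfrac12-\Pr[\tdeg(f)\le d]\le2\Pr\big[\rank(S)\ne\min(|S|,N/2)\big].
\]
The equal split predicted by Wang and Williams would follow if the right-hand side tended to $0$. Our argument needs the gap in \eqref{eq:rate} and does not show this.
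\end{remark}

\section{Polynomials Vanishing on a Random Half of the Cube}\label{sec:vanish}

\begin{theorem}\label{th:vanish}
Let $n$ be large enough, let $0\le r\le\lfloor n/2\rfloor-1$, and let $S\subseteq\F_2^n$ be uniformly random. Then
\[
\Pr[\text{some nonzero }g\in\RM(r)\text{ vanishes on }S]\le2^{-(1-n^{-2})2^{n-r}}.
\]
\end{theorem}

Throughout this section we fix
\[
L=\big\lceil3\sqrt{n\ln n}\,\big\rceil+4,\qquad\beta=2^{-L},\qquad\delta=\frac1{12\sqrt n}.
\]
Both $\beta$ and $\delta$ are $N^{-o(1)}$. We call $g$ \emph{heavy} if $|g|>\beta N$, and \emph{light} otherwise.

\subsection{Ruling Out Heavy Polynomials}

We need the following form of the theorem of \citet{BK97}.

\begin{lemma}\label{lem:sharp}
Let $n$ be large enough and $p\in[\frac13,\frac12]$. Let $\phi$ be a $\{0,1\}$-valued function of a $p$-random subset of $\F_2^n\setminus\{0\}$ that is invariant under $\GL(n,\F_2)$. If $\Var(\phi)\ge N^{-1/20}$, then
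\[
\Inf(\phi)\ge\frac{n\ln n}{100}\Var(\phi).
\]
\end{lemma}

\begin{proof}
See Appendix~\ref{app:proofs}.
\end{proof}

For $S\subseteq\F_2^n$, define the space of surviving polynomials and its support:
\[
W(S)=\{g\in\RM(r_0):g\text{ vanishes on }S\},\qquad
B(S)=\{x:g(x)=1\text{ for some }g\in W(S)\}.
\]
Both shrink as $S$ grows. Adding $x$ to $S$ lowers $\dim W(S)$ by $1$ if $x\in B(S)$, and leaves it unchanged otherwise.

\begin{lemma}\label{lem:dim}
If $S$ is $(\frac12-\delta)$-random, then $\E\dim W(S)\le\beta^2N$.
\end{lemma}

\begin{proof}
For $S\subseteq\F_2^n\setminus\{0\}$, let $\phi(S)$ be the indicator of $0\in B(S)$. This function is decreasing and $\GL(n,\F_2)$-invariant. Let $h(p)$ be its mean on a $p$-random set. Then $\Var(\phi)=h(1-h)$, and $h'=-\Inf(\phi)$ by \eqref{eq:russo}.

Let $\kappa(p)=\E\dim W(S)$ for a $p$-random $S\subseteq\F_2^n$. By \eqref{eq:russo} and translation invariance, $\kappa'(p)=-Nh(p)$. Since $\kappa(1)=0$,
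\begin{equation}\label{eq:area}
\kappa(p)=N\int_p^1h(q)\,dq.
\end{equation}
Put $p_1=\frac12-2\delta$ and $p_2=\frac12-\delta$. By \eqref{eq:rate}, $\kappa(0)/N\le\frac12-3\delta=p_1-\delta$. As $h$ is nonincreasing, \eqref{eq:area} gives $p_1h(p_1)\le p_1-\delta$. Hence $h(p_1)\le1-2\delta$.

Suppose that $h(p_2)>\beta^2$. Then $h(1-h)\ge2\delta\beta^2\ge N^{-1/20}$ throughout $[p_1,p_2]$. On this interval, Lemma~\ref{lem:sharp} gives
\[
\frac d{dp}\ln\frac h{1-h}=-\frac{\Inf(\phi)}{\Var(\phi)}\le-\frac{n\ln n}{100}.
\]
Integrating, we obtain
\[
h(p_2)\le\frac1{2\delta}\exp\Big(-\frac{\delta n\ln n}{100}\Big)=6\sqrt n\,\exp\Big(-\frac{\sqrt n\,\ln n}{1200}\Big).
\]
For large $n$ this is smaller than $\beta^2=\exp(-O(\sqrt{n\ln n}))$, a contradiction. So $h(p_2)\le\beta^2$, and \eqref{eq:area} gives $\kappa(p_2)\le\beta^2N$.
\end{proof}

The remaining density $\delta$ turns this bound on the expected dimension into a bound on the support that fails only with very small probability.

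\begin{lemma}\label{lem:heavy}
If $S$ is uniformly random, then some heavy $g\in\RM(r_0)$ vanishes on $S$ with probability at most $2^{-N^{0.99}}$.
\end{lemma}

\begin{proof}
Such a $g$ forces $|B(S)|>\beta N$. Start with a $(\frac12-\delta)$-random set $S_0$. Add $M$ independent uniform points one at a time, where $M$ is an independent Poisson variable of mean $\delta N$. The resulting set $S_1$ is $p$-random for some $p\le\frac12-\delta+(1-e^{-\delta})\le\frac12$. By monotonicity, it suffices to bound $\Pr[|B(S_1)|>\beta N]$.

Changing one element of $S_0$ changes $\dim W(S_0)$ by at most $1$. By Lemma~\ref{lem:dim} and McDiarmid's inequality,
\[
\Pr[\dim W(S_0)>2\beta^2N]\le e^{-2\beta^4N}.
\]
Call a step \emph{good} if it lowers the dimension, or if the support has size at most $\beta N$ before the step. Given $M$ and the past, each step is good with probability at least $\beta$. So the number of good steps stochastically dominates a Poisson variable of mean $\beta\delta N$. This mean is at least $4\beta^2N$. Hence there are more than $2\beta^2N$ good steps, except with probability at most $e^{-\beta\delta N/8}$.

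If $|B(S_1)|>\beta N$, then every good step lowered the dimension, so there were at most $\dim W(S_0)$ good steps. One of the two exceptional events must then have occurred. Their total probability is at most $e^{-2\beta^4N}+e^{-\beta\delta N/8}\le2^{-N^{0.99}}$.
\end{proof}

\subsection{Ruling Out Light Polynomials}

Let $A(\ell)$ be the number of $g\in\RM(r_0)$ with $|g|\le2^{n-\ell}$. The next estimate is of the type proved by \citet{SS20}.

\begin{lemma}\label{lem:light}
For $L\le\ell\le r_0$ we have $\log_2A(\ell)\le2^{n-\ell}/n^3$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:proofs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:vanish}]
Let $w=2^{n-r}$, so that $w\ge2^{n/2}$. A fixed nonzero $g\in\RM(r)$ vanishes on $S$ with probability $2^{-|g|}\le2^{-w}$.

If $r<n/10$, then $\dim\RM(r)\le2^{n/2}$ and $w>N^{0.9}$. A union bound over all of $\RM(r)$ gives probability at most $2^{2^{n/2}-w}\le2^{-(1-n^{-2})w}$.

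Now let $r\ge n/10$, so that $w\le N^{0.9}$. Every nonzero light $g\in\RM(r)$ satisfies $2^{n-\ell-1}<|g|\le2^{n-\ell}$ for some integer $\ell$ with $L\le\ell\le r$. The polynomials in this class have weight at least $w_\ell=\max(w,2^{n-\ell-1})$. By Lemma~\ref{lem:light}, there are at most $2^{2w_\ell/n^3}$ of them. So one of them vanishes on $S$ with probability at most
\[
2^{-(1-2n^{-3})w_\ell}\le2^{-(1-2n^{-3})w}.
\]
We sum over $\ell$ and use Lemma~\ref{lem:heavy} for the heavy polynomials. The total is at most
\[
n\,2^{-(1-2n^{-3})w}+2^{-N^{0.99}}\le2^{-(1-n^{-2})w}.\qedhere
\]
\end{proof}

\section{Algebraic Immunity and Rational Degree}\label{sec:other}

\subsection{Prescribed Zeros over $\F_2$}

The \emph{algebraic immunity} $\AI(f)$ is the least degree of a nonzero $g:\F_2^n\to\F_2$ that vanishes on $f^{-1}(0)$ or on $f^{-1}(1)$. We call $f$ \emph{balanced} if these two sets have the same size.

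\begin{theorem}\label{th:ai}
Almost every Boolean function, and almost every balanced Boolean function, satisfies $\lfloor n/2\rfloor\le\AI(f)\le\lceil n/2\rceil$.
\end{theorem}

\begin{proof}
The upper bound holds for every $f$ \citep{CM03}: one of the two sets has at most $N/2$ points, while $\dim\RM(\lceil n/2\rceil)>N/2$. For a uniformly random $f$, each of the two sets is uniformly random. Theorem~\ref{th:vanish} then gives $\Pr[\AI(f)\le r_0]\le2\cdot2^{-\sqrt N}$. Conditioning on $f$ being balanced multiplies this bound by at most $N+1$.
\end{proof}

\subsection{Prescribed Zeros over $\R$}

The \emph{rational degree} $\rdeg(f)$ is the least $d$ such that $f=P/Q$ on the cube, where $P$ and $Q$ are real polynomials of degree at most $d$ and $Q$ has no zero on the cube.

\begin{theorem}\label{th:rdeg}
Almost every Boolean function satisfies $\lfloor n/2\rfloor\le\rdeg(f)\le\lceil n/2\rceil$.
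\end{theorem}

\begin{proof}
Suppose that $f$ is not identically zero and $\rdeg(f)\le r_0$. Then a nonzero real polynomial of degree at most $r_0$ vanishes on $f^{-1}(0)$. Vanishing is a linear condition with integer coefficients, so some such polynomial has integer coefficients with greatest common divisor $1$. Reducing it modulo $2$ gives $\AI(f)\le r_0$. The lower bound thus follows from Theorem~\ref{th:ai}.

For the upper bound, let $d=\lceil n/2\rceil$, let $f$ be uniformly random, and put $S_b=f^{-1}(b)$ for $b\in\{0,1\}$. For fixed $x$, the set $S_b\cup\{x\}$ is distributed as a uniformly random set conditioned on containing $x$. By \eqref{eq:dependent}, it is dependent with probability at most $2\cdot2^{-\sqrt N}$. So with probability $1-o(1)$, none of these $2N$ sets is dependent.

In that case, for each $x\notin S_b$ there is a polynomial of degree at most $d$ that vanishes on $S_b$ but not at $x$. A generic linear combination $P_b$ of these polynomials has zero set exactly $S_b$ in the cube. Then $f=P_0/(P_0+P_1)$.
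\end{proof}

\section{Conclusion}

Counting sign patterns gives the right answer for the threshold degree of a typical Boolean function: degree $\lceil n/2\rceil$ suffices, and the fraction of exceptions is doubly exponentially small. Algebraic immunity and rational degree concentrate on the same values. For odd $n$, it remains open whether the two possible threshold degrees are asymptotically equally likely.

\appendix
\section{Omitted Proofs}\label{app:proofs}

The proof of Lemma~\ref{lem:sharp} uses random restrictions, as do \citet{BK97} and \citet{KKLMS20}, together with the arguments of \citet{KKL88} and \citet{Fri98}. It is short because we can afford an additive error of $N^{-\Omega(1)}$.

Identify a $p$-random set with its indicator vector $\xi$. The functions $\chi_T=\prod_{y\in T}\frac{\xi_y-p}{\sqrt{p(1-p)}}$ form an orthonormal basis. We write $G=\sum_T\widehat G(T)\chi_T$, and we let $G^{\le m}$ be the part of this sum with $|T|\le m$.

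\begin{fact}[{Hypercontractivity; \citealp[Ch.~10]{OD14}}]\label{fact:hyper}
For $p\in[\frac13,\frac12]$ and every real function $G$,
\[
\|G^{\le m}\|_4\le3^m\|G^{\le m}\|_2\qquad\text{and}\qquad\|G^{\le m}\|_2\le3^m\|G\|_{4/3}.
\]
\end{fact}

Let $\psi$ be $\{0,1\}$-valued. The difference $\psi(S\cup\{y\})-\psi(S\setminus\{y\})$ takes values in $\{0,\pm1\}$, is nonzero with probability $\Inf_y(\psi)$, and equals $(p(1-p))^{-1/2}\sum_{T\ni y}\widehat\psi(T)\chi_{T\setminus\{y\}}$. Parseval's identity and Fact~\ref{fact:hyper} therefore give
\begin{equation}\label{eq:kkl}
\sum_T|T|\,\widehat\psi(T)^2\le\Inf(\psi)\qquad\text{and}\qquad
\sum_{T\ni y,\ |T|\le m}\widehat\psi(T)^2\le9^m\Inf_y(\psi)^{3/2}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:sharp}]
Let $k=\lfloor\frac12\log_2n\rfloor$ and $t=\lfloor kn/32\rfloor$. For large $n$,
\[
t/2\ge(n\ln n)/100,\qquad3^t\le N^{k/16},\qquad(2t)^k=N^{o(1)}.
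\]
We may assume $\Inf(\phi)\le t$, since otherwise we are done. We will show that
\begin{equation}\label{eq:low}
\sum_{1\le|T|\le t}\widehat\phi(T)^2\le N^{-1/16+o(1)}.
\end{equation}
Since $\Var(\phi)\ge N^{-1/20}$, at least half of the variance then comes from sets with $|T|>t$. By \eqref{eq:kkl}, this gives $\Inf(\phi)\ge\frac t2\Var(\phi)$, as required. Each $T$ is a set of vectors in $\F_2^n$, and we split the sum in \eqref{eq:low} according to the dimension of its span.

\medskip
\noindent\textbf{Sets of Small Dimension.} If $T$ spans fewer than $k$ dimensions, then $|T|\le2^k\le\sqrt n$. By symmetry, every influence is at most $t/(N-1)$. By \eqref{eq:kkl}, the nonempty sets of this kind contribute at most
\[
9^{\sqrt n}\,(N-1)\Big(\frac t{N-1}\Big)^{3/2}=N^{-1/2+o(1)}.
\]

\medskip
\noindent\textbf{Restricting the Other Sets.} Let $\omega$ be the sum of $\widehat\phi(T)^2$ over the sets $T$ with $|T|\le t$ that span at least $k$ dimensions. Let $J$ be a $(1/t)$-random set of coordinates. For each such $T$, the intersection $T\cap J$ is a linearly independent $k$-set with probability at least $t^{-k}(1-1/t)^t\ge t^{-k}/4$.

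Let $\mathcal Y$ be the family of linearly independent $k$-subsets of $J$. For $Y\in\mathcal Y$ and an assignment $z$ to the coordinates outside $J$, define
\[
F_Y(z)=\sum_{T:\ T\cap J=Y}\widehat\phi(T)\chi_{T\setminus J}(z),\qquad
G_Y(z)=\sum_{T:\ T\cap J=Y,\ |T|\le t}\widehat\phi(T)\chi_{T\setminus J}(z).
\]
By averaging, we can fix $J$ so that
\begin{equation}\label{eq:omega}
\frac{\omega}{4t^k}\le\sum_{Y\in\mathcal Y}\|G_Y\|_2^2=\sum_{Y\in\mathcal Y}\langle F_Y,G_Y\rangle.
\end{equation}
We have $\|G_Y\|_2\le\|F_Y\|_2$ and $\sum_Y\|F_Y\|_2^2\le1$. Also $F_Y(z)=\widehat{\phi_z}(Y)$, where $\phi_z$ is the Boolean function of the coordinates in $J$ obtained by fixing $z$.

The group $\GL(n,\F_2)$ acts transitively on ordered linearly independent $k$-tuples. There are at least $(N/2)^k$ such tuples, and a set of size at most $t$ contains at most $t^k$ of them. Since $\widehat\phi$ is invariant, every $Y\in\mathcal Y$ satisfies
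\begin{equation}\label{eq:orbit}
\|G_Y\|_2^2\le\sum_{T\supseteq Y,\ |T|\le t}\widehat\phi(T)^2\le(2t/N)^k.
\end{equation}
Put $\tau=N^{-k/4}$ and write $F_Y=F'_Y+F''_Y$, where $F'_Y=F_Y\cdot\mathbf 1[|F_Y|\le\tau]$.

\medskip
\noindent\textbf{Small Values.} Fix $z$, and let $H=\{y\in J:\Inf_y(\phi_z)\ge N^{-1/4}\}$. Then $|H|\le N^{1/4}\Inf(\phi_z)$. We bound $\sum_YF'_Y(z)^2$ in two parts.
\begin{itemize}
\item The sets $Y\not\subseteq H$ contribute at most $\sum_{y\in J\setminus H}9^k\Inf_y(\phi_z)^{3/2}\le9^kN^{-1/8}\Inf(\phi_z)$, by \eqref{eq:kkl}.
\item The sets $Y\subseteq H$ contribute at most $\min(1,|H|^k\tau^2)\le(|H|^k\tau^2)^{1/k}\le N^{-1/4}\Inf(\phi_z)$.
\end{itemize}
Since $\E_z\Inf(\phi_z)\le\Inf(\phi)\le t$, we get $\sum_Y\|F'_Y\|_2^2\le N^{-1/8+o(1)}$. By Cauchy--Schwarz,
\[
\sum_Y\langle F'_Y,G_Y\rangle\le N^{-1/16+o(1)}.
\]

\medskip
\noindent\textbf{Large Values.} Pointwise, $|F''_Y|^{4/3}\le\tau^{-2/3}F_Y^2$. Hence $\|F''_Y\|_{4/3}\le\tau^{-1/2}\|F_Y\|_2^{3/2}$. The function $G_Y$ has degree at most $t$, so H\"older's inequality and Fact~\ref{fact:hyper} give
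\[
\langle F''_Y,G_Y\rangle\le3^t\tau^{-1/2}\|F_Y\|_2^{3/2}\|G_Y\|_2
\le3^t\Big(\frac{\|G_Y\|_2}{\tau}\Big)^{1/2}\|F_Y\|_2^2.
\]
Summing over $Y$ and using \eqref{eq:orbit}, we obtain
\[
\sum_Y\langle F''_Y,G_Y\rangle\le N^{k/16}\,(2t)^{k/4}N^{-k/8}\le N^{-1/16+o(1)}.
\]
Substituting both estimates into \eqref{eq:omega} gives $\omega\le N^{-1/16+o(1)}$. This proves \eqref{eq:low}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:light}]
Fix $i$ with $L\le i\le r_0$, and put $m=i-4$. We compare $A(i)$ with $A(i+1)$. For $g\in\RM(r_0)$ and an $m$-dimensional subspace $U\subseteq\F_2^n$, define
\[
g_U(x)=\sum_{u\in U}g(x+u).
\]

\medskip
\noindent\textbf{There Are Few Functions $g_U$.} Choose linear coordinates in which $U$ is spanned by the first $m$ basis vectors. Then $g_U$ is the coefficient of $x_1\cdots x_m$ in $g$, which is a polynomial of degree at most $r_0-m$ in the other $n-m$ variables. We have $r_0-m\le\frac{n-m}2-\frac m2$ and $m\ge3\sqrt{n\ln n}$. By Hoeffding's inequality,
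\[
\binom{n-m}{\le r_0-m}\le2^{n-m}e^{-m^2/(2n)}\le16\cdot2^{n-i}n^{-9/2}.
\]
There are at most $2^{n^2}$ subspaces $U$. So as $g$ and $U$ vary, $g_U$ ranges over at most $2^{b_i}$ functions, where $b_i=n^2+16\cdot2^{n-i}n^{-9/2}$.

\medskip
\noindent\textbf{They Approximate $g$.} Suppose that $|g|\le2^{n-i}$, and choose $U$ uniformly. A fixed nonzero vector lies in $U$ with probability $(2^m-1)/(N-1)\le2^m/N$. So for every $x$,
\[
\Pr[g_U(x)\ne g(x)]\le|g|\,2^m/N\le1/16.
\]
Take $s=i+2\le n$ independent choices of $U$, and form the pointwise majority of the functions $g_U$, breaking ties by $0$. At each $x$, it differs from $g(x)$ with probability at most $2^s16^{-s/2}=2^{-i-2}$. Hence some such majority differs from $g$ in at most $2^{n-i-2}$ points. Assign one to $g$.

\medskip
\noindent\textbf{Counting.} There are at most $2^{nb_i}$ possible majorities. Two polynomials that are assigned the same one differ by an element of $\RM(r_0)$ of weight at most $2^{n-i-1}$. Therefore $A(i)\le2^{nb_i}A(i+1)$. By Fact~\ref{fact:rm}, $A(r_0+1)=1$. It follows that
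\[
\log_2A(\ell)\le n\sum_{i=\ell}^{r_0}b_i\le n^4+32\cdot2^{n-\ell}n^{-7/2}\le2^{n-\ell}/n^3,
\]
where the last step holds for large $n$ because $2^{n-\ell}\ge2^{n/2}$.
\end{proof}

\end{document}
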